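\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\II}{\mathbb{I}}
\DeclareMathOperator{\slope}{sl}
\DeclareMathOperator{\codim}{codim}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{rmk}{Remark}

\title{Sums of spread sets over tori and groups of prime order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Call a compact set $A\subseteq\TT^n$ $R$-spread if it carries a probability measure whose image in each $m$-dimensional quotient torus has density at most $R^m$. We show that such a set satisfies
\[\mu(A+B)\geq \mu(B)^{1-c/R}\]
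for every compact $B$, where $c>0$ is an absolute constant. This higher-dimensional counterpart of the Cauchy--Davenport theorem is sharp up to the value of $c$. We deduce that the subspace flatness theorem holds without any convexity assumption, and we obtain Bogolyubov lemmas of asymptotically optimal rank for iterated sumsets, both over tori and for dense subsets of $\ZZ/p\ZZ$.
\end{abstract}

\section{Introduction}

For subsets $A$ and $B$ of an abelian group, write $A+B$ for their sumset, $kA$ for the sum of $k$ copies of $A$ and $\lambda\cdot A$ for the dilate $\{\lambda a:a\in A\}$. Let $\TT=\RR/\ZZ$ and let $\mu$ denote Haar probability measure. The continuous form of the Cauchy--Davenport theorem, due to Macbeath~\cite{M53} and Kneser~\cite{K56}, states that
\[\mu(A+B)\geq\min\{\mu(A)+\mu(B),1\}\]
for all nonempty compact $A,B\subseteq\TT^n$. Equality holds for preimages of arcs under a character, but the bound is very weak for sets which use many dimensions. For instance, it only shows that about $\rho^{-n}$ copies of the cube $[0,\rho]^n$ add up to $\TT^n$, when $\lceil\rho^{-1}\rceil$ are enough.

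Such sets matter even over $\ZZ/p\ZZ$. Conlon and Lim~\cite{CL24} built dense sets with $A+\lambda\cdot A$ small out of boxes in high-dimensional tori. Their lower bound on $|A+\lambda\cdot A|$ rests on Sanders' Bogolyubov--Ruzsa lemma~\cite{S12}, and they traced the gap between their two bounds to the fact that this lemma overestimates the dimension of a set of given doubling. Our aim is to prove a sumset inequality which detects dimension correctly.

Throughout, logarithms are to base $2$, and $c,C$ are positive absolute constants which may change from line to line. A \emph{quotient map} is a continuous surjective homomorphism $\pi:\TT^n\to\TT^m$. Following the use of the word by Kelley and Meka~\cite{KM23}, we say that a compact set $A\subseteq\TT^n$ is \emph{$R$-spread} if it supports a probability measure $\nu$ such that
\[\pi_*\nu\leq R^m\mu\qquad\text{for every quotient map }\pi:\TT^n\to\TT^m.\]
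This holds, for example, if $\mu(A)>0$ and the density of $A$ on each coset of each subtorus of codimension $m$ is at most $R^m\mu(A)$. Our main result is the following.

\begin{thm}\label{thm:main}
If $A,B\subseteq\TT^n$ are compact and $A$ is $R$-spread, then
\[\mu(A+B)\geq\mu(B)^{1-c/R}.\]
\end{thm}

The bound depends on neither $n$ nor $\mu(A)$. It is sharp up to the value of $c$ for all $n$ and $R$, since $A=[0,1/R]^n$ is $R$-spread and $B=[0,\frac12]^n$ has $\mu(A+B)\leq\mu(B)^{1-3/R}$.

Our first application says that a set can only be slow to generate the torus if it has small volume in some quotient.

\begin{thm}\label{thm:flat}
Let $\rho>0$ and let $A\subseteq\TT^n$ be a compact set with $\mu(\pi(A))\geq\rho^m$ for every quotient map $\pi:\TT^n\to\TT^m$. Then $kA=\TT^n$ for all $k\geq C\rho^{-1}\log^2(2n)$.
\end{thm}

One factor of $\log n$ is necessary. When $A$ is a small convex body, this is the subspace flatness problem of Kannan and Lov\'asz~\cite{KL88}. They obtained a factor of $n$, which was reduced to $O(\log^3n)$ by Reis and Rothvoss~\cite{RR23} and to $O(\log^{3/2}n)$ by Letwin, Reis and Rothvoss~\cite{LRR26} (see also the very recent preprint~\cite{X26} on the conjectured $O(\log n)$). We claim nothing new for convex bodies. The point of Theorem~\ref{thm:flat} is that a polylogarithmic bound holds for arbitrary sets.

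Our second application is to the Bogolyubov lemma.

\begin{thm}\label{thm:bog}
Let $A\subseteq\TT^n$ be compact with $\mu(A)\geq\alpha>0$.
\begin{enumerate}[label=(\roman*)]
\item If $R\geq2$ and $k\geq CR\log\log(4/\alpha)$, then $kA$ contains a coset of a subtorus of codimension at most $\log(1/\alpha)/\log R$.
\item If $\mu(A+A)\leq K\mu(A)$, $\epsilon\in(0,1)$ and $k\geq C_\epsilon\log\log(4K)$, then $kA$ contains a coset of a subtorus of codimension at most $(1+\epsilon)\log K$.
\end{enumerate}
\end{thm}

For $A=[0,1/2k]^n$, the only cosets inside $kA$ are points, which have codimension $n=\log(1/\alpha)/\log(2k)=\log K$. Thus, the leading constant is optimal in (ii), and also in (i) once $k$ exceeds every fixed power of $\log\log(4/\alpha)$.

These results carry over to dense subsets of $\ZZ/p\ZZ$. By a \emph{Bohr set of rank $m$ and radius $\delta$}, we mean any translate of a set of the form $\{x:\|\xi_ix/p\|\leq\delta\text{ for }1\leq i\leq m\}$. We call $A\subseteq\ZZ/p\ZZ$ \emph{$(R,\delta)$-spread} if, for every $m$, its density on each such set is at most $R^m|A|/p$.

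\begin{thm}\label{thm:prime}
For all $\alpha,\epsilon\in(0,1)$ and $R,K\geq2$, there is $\delta>0$ such that the following hold for every prime $p\geq1/\delta$ and every $A\subseteq\ZZ/p\ZZ$ with $|A|\geq\alpha p$.
\begin{enumerate}[label=(\roman*)]
\item If $A$ is $(R,\delta)$-spread and $|B|=\beta p$, then $|A+B|\geq(\beta^{1-c/R}-\epsilon)p$.
\item If $k\geq CR\log\log(4/\alpha)$, then $kA$ contains a Bohr set of radius $\delta$ and rank at most $\log(1/\alpha)/\log R$.
\item If $|A+A|\leq K|A|$ and $k\geq C_\epsilon\log\log(4K)$, then $kA$ contains a Bohr set of radius $\delta$ and rank at most $(1+\epsilon)\log K$.
\end{enumerate}
\end{thm}

Dilation preserves spreadness, so iterating (i) gives a covering theorem for sums of dilates. If $A$ is $(R,\delta)$-spread for a suitable $\delta=\delta(\alpha,R)$, then
\[\lambda_1\cdot A+\dots+\lambda_k\cdot A=\ZZ/p\ZZ\]
for all nonzero $\lambda_1,\dots,\lambda_k$ as soon as $k\geq CR\log\log(4/\alpha)$. Cauchy--Davenport would require about $1/\alpha$ summands.

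To put (ii) and (iii) in context, Chang's lemma~\cite{C02} gives rank $O(\log(1/\alpha))$ with about $\log(1/\alpha)$ summands. For $2A-2A$, Sanders~\cite{S12} obtained rank $O(\log^4(2/\alpha))$, and Hosseini, Kelley and Lovett~\cite{HKL26} recently lowered the exponent to $3$ (see also~\cite{F26,PRS26} for $\FF_2^n$). The value $\log K$ is the dimension in the Freiman--Bilu theorem~\cite{B99}, and it is of the order that Conlon and Lim hoped for. However, they asked for it inside $2A-2A$, and we do not achieve this. Our number of summands grows, albeit very slowly, and we give no explicit bound on $\delta$.

The one deep input to our proofs is the polynomial Freiman--Ruzsa theorem over $\FF_2$ of Gowers, Green, Manners and Tao~\cite{GGMT25}. We recall it in Section~\ref{sec:def} and use it in Section~\ref{sec:f2} to prove an entropy contraction inequality over $\FF_2^n$. In Section~\ref{sec:torus}, we lift this inequality to the torus, one layer of $2$-torsion at a time. The linear dependence on $R$ comes from working with a sum of dilates of $A$ by powers of $2$. The remaining theorems are derived in Sections~\ref{sec:cover} and~\ref{sec:prime}.

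\section{The entropy deficiency}\label{sec:def}

Let $G$ be a closed subgroup of a torus, such as $\FF_2^n$. A \emph{source} on $G$ is a $G$-valued random variable $X$ together with a further random variable $\omega$, its \emph{side information}. We identify sources that differ by a translation determined by $\omega$. The \emph{deficiency} $D(X)$ is the expected Kullback--Leibler divergence from $\mu$ of the law of $X$ given $\omega$. We write $D(X\mid Y)$ for the deficiency after $Y$ is added to the side information, so that $D(X\mid Y)\geq D(X)\geq0$. If $X$ takes values in a set $A$, then
\begin{equation}\label{eq:support}
D(X)\geq\log(1/\mu(A)),
\end{equation}
with equality if $X$ is uniform on $A$ and has no side information.

A sum of sources is always an independent sum, with the side information pooled. For a closed subgroup $H$, let $X/H$ be the image of $X$ in $G/H$. The \emph{fibre} $X_H$ is the source on $H$ obtained by adding $X/H$ to the side information and translating $X$ into $H$ by a measurable choice of coset representative. For $H'\subseteq H$, we have $(X_H)_{H'}=X_{H'}$ and $X_H/H'=(X/H')_{H/H'}$. The chain rule gives
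\begin{equation}\label{eq:chain}
D(X)=D(X/H)+D(X_H)
\end{equation}
and, since conditioning increases deficiency,
\begin{equation}\label{eq:fibre}
D((X+Y)_H)\leq D(X_H+Y_H)\leq D(X_H).
\end{equation}
In particular, $D(X+Y)\leq D(X)$.

Now let $G=\FF_2^n$. Entropy $\HH$ and mutual information $\II$ will always be conditioned on the side information of all the sources involved, so $D(X)=n-\HH(X)$. The \emph{slope} $\slope(X)$ is the least $\lambda\geq0$ such that $D(X/W)\leq\lambda\codim W$ for every subspace $W$. Neither adding an independent source nor forgetting side information can increase the slope.

For ordinary random variables, the Ruzsa distance is $d[X;Y]=\HH(X'+Y')-\frac12\HH(X)-\frac12\HH(Y)$, where $X',Y'$ are independent copies of $X,Y$. It satisfies the triangle inequality and, if $u_W$ is uniform on a subspace $W$, then
\begin{equation}\label{eq:dist}
2d[X;u_W]=\HH(X/W)+D(X_W).
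\end{equation}
We need the entropic polynomial Freiman--Ruzsa theorem and the entropic Balog--Szemer\'edi--Gowers lemma, which are Theorem~1.8 and Lemma~A.2 of~\cite{GGMT25}.

\begin{thm}\label{thm:ggmt}
Let $X,Y$ be $\FF_2^n$-valued random variables, not necessarily independent.
\begin{enumerate}[label=(\roman*)]
\item There is a subspace $W$ with $d[X;u_W]+d[Y;u_W]\leq11\,d[X;Y]$.
\item If $Z=X+Y$, then $\EE_{z\sim Z}\,d[(X\mid Z=z);(Y\mid Z=z)]\leq3\II(X;Y)+2\HH(Z)-\HH(X)-\HH(Y)$.
\end{enumerate}
\end{thm}

\section{The inequality over $\FF_2$}\label{sec:f2}

The goal of this section is to show that adding a source of small slope removes a constant proportion of the deficiency of any other source, however small that deficiency is.

\begin{thm}\label{thm:f2}
There is an absolute constant $\eta\in(0,\frac12)$ such that if $X$ and $Z$ are sources on $\FF_2^n$ with $\slope(X)\leq\eta$, then $D(Z+X)\leq(1-\eta)D(Z)$.
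\end{thm}

Given independent copies $X_1,\dots,X_q$ of a source $X$, let $X^{[q]}$ be $X_1$, with side information consisting of that of all the copies and the sums $X_1+X_i$. For independent sources $X$ and $Y$,
\begin{equation}\label{eq:two}
D(X\mid X+Y)=D(X)+D(Y)-D(X+Y).
\end{equation}
Hence, the numbers $f_q=D(X^{[q]})$ satisfy
\begin{equation}\label{eq:f}
D(X^{[a]}+X^{[b]})=f_a+f_b-f_{a+b},
\end{equation}
and so $f_q\leq qf_1$. As in channel polarization~\cite{A09}, let $X^+=X^{[2]}$ and let $X^-$ be the sum of two independent copies of $X$. Then $D(X^+)+D(X^-)=2D(X)$ and $(X^{[q]})^+=X^{[2q]}$. We compose these operations from left to right, so $X^{-+}=(X^-)^+$.

If $u$ is uniform on $\FF_2^n$, then $D(X^{[q]}/W)=\II(u/W;u+X_1,\dots,u+X_q)$. An observation of $u+X^-$ can be simulated from one observation of $u+X$, and an observation of $u+X^+$ from two. By data processing,
\begin{equation}\label{eq:degrade}
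\slope(X^w)\leq\slope(X^{[2^J]})\qquad\text{if the word $w$ has at most $J$ plus signs.}
\end{equation}

The key step is the next lemma. Its proof starts as in the endgame of~\cite{GGMT25}, which produces a subspace depending on the fibre. Cohen and Zakharov~\cite{CZ25} met the same difficulty in proving a related statement for sparse sets. We handle it by comparing the subspaces along the lines of a grid.

\begin{lem}\label{lem:gain}
There are absolute constants $\lambda_0,c_0\in(0,1)$ such that if $\slope(X^{-+})\leq\lambda_0$, then
\[D(X^{+-})+D(X^{--})\geq(2+c_0)D(X^-).\]
\end{lem}

\begin{proof}
Let $X_1,\dots,X_4$ be independent copies of $X$, and set $T=X_1+X_2$ and $S=X_1+\dots+X_4$. Then $X^{-+}$ is $T$ given $S$, while $X^{+-}$ is $T$ given $S$ and $X_1+X_3$. Write
\[d=D(X^-),\qquad e=D(X^{-+})=2d-D(X^{--}),\qquad I=\II(T;X_1+X_3\mid S).\]
Then $d\leq e\leq2d$ and $D(X^{+-})=e+I$. The left-hand side in the lemma is $2d+I$, so we must show that $d=O(I)$.

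\medskip
\emph{A random subspace.} Let $Z=X_2+X_3$, the sum of $T$ and $X_1+X_3$. By symmetry, these three variables have the same entropy given $S$, and any two have mutual information $I$ given $S$. Apply Theorem~\ref{thm:ggmt}(ii) conditionally on $S$ and the side information, followed by Theorem~\ref{thm:ggmt}(i) and~\eqref{eq:dist}. We obtain a subspace $W$, determined by $Z$, $S$ and the side information, with
\begin{equation}\label{eq:close}
\HH(T/W\mid Z,S)+D(T_W\mid Z,S)\leq66I.
\end{equation}
Now sample $Z'$ from the law of $Z$ given $T$, $S$ and the side information, using fresh randomness, and redefine $W$ using $Z'$ in place of $Z$. Then~\eqref{eq:close} holds with $Z'$. Let $\Theta=(W,T/W)$, let $N=W^\perp$ and let $s=\EE\dim N$. By~\eqref{eq:close},
\begin{equation}\label{eq:theta}
\II(X_1,\dots,X_4;\Theta\mid S)\leq\II(T;Z'\mid S)+\HH(T/W\mid Z',S)\leq67I
\end{equation}
and $e\leq D(T\mid Z',S)\leq s+66I$.

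The pair $(S,\Theta)$ determines the value of every functional in $N$ at $T$, and also at $X_3+X_4=T+S$. So for any fixed subspace $F$ of the dual, our hypothesis and~\eqref{eq:theta} give
\begin{equation}\label{eq:generic}
\EE\dim(N\cap F)\leq D(T/F^\perp\mid S,\Theta)\leq\lambda_0\dim F+67I.
\end{equation}

\emph{Lines of a grid.} Take $17$ independent copies of each of $X_1,\dots,X_4$. Each $\mathbf i\in[17]^4$ selects a quadruple, from which we generate $S_{\mathbf i}$, $\Theta_{\mathbf i}$ and $N_{\mathbf i}$ as above, using independent fresh randomness. Fix a direction $j\in[4]$ and let $s_q$ be the expected dimension of the sum of the $N_{\mathbf i}$ over $q$ points on a line in that direction.

Suppose first that $j\in\{3,4\}$, so that these $q$ quadruples share $T$. Their sums $S_1,\dots,S_q$ carry the same information as $T+Y$ together with the side information of $Y$, where $Y=X+X^{[q]}$ is independent of $T$. Since $D(T+Y)\geq D(X^{--})$, equations~\eqref{eq:two} and~\eqref{eq:f} give
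\[D(T\mid S_1,\dots,S_q)\leq d+D(Y)-D(X^{--})=e-d+f_1+f_q-f_{q+1}.\]
The $q$ variables $\Theta_{\mathbf i}$ are conditionally independent given the quadruples, so, by~\eqref{eq:theta}, revealing them raises this deficiency by at most $67qI$. Doing so confines $T$ to an affine subspace of expected codimension $s_q$. Therefore,
\[s_q\leq e-d+f_1+f_q-f_{q+1}+67qI.\]
The same argument applies for $j\in\{1,2\}$, with $X_3+X_4$ in place of $T$. Now $2f_1-f_2=d$ and $2f_2-f_4=e+I$, so
\[s_2+s_3\leq3e-d+O(I)\leq\tfrac52e+O(I)\leq\tfrac52s+O(I).\]
In terms of the nonnegative increments $a_j=s_2-s$ and $b_j=s_3-s_2$, this says that
\begin{equation}\label{eq:ab}
2a_j+b_j\leq\tfrac12s+O(I).
\end{equation}

\emph{The diagonal.} The subspaces $N_l=N_{(l,l,l,l)}$ are independent, so~\eqref{eq:generic} gives
\begin{equation}\label{eq:diag}
\EE\dim(N_1+\dots+N_q)\geq qs-\binom q2\lambda_0s-67qI.
\end{equation}
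Moving from $(1,1,1,1)$ to $(2,2,2,2)$ one coordinate at a time shows that $\EE\dim(N_1+N_2)\leq s+\sum_ja_j$. Thus, $\sum_ja_j\geq(1-\lambda_0)s-O(I)$, and~\eqref{eq:ab} yields $\sum_jb_j\leq2\lambda_0s+O(I)$.

Finally, add up all the $N_{\mathbf i}$, ordered by the number of coordinates of $\mathbf i$ which exceed $2$. The first $16$ contribute at most $16s$ to the expected dimension. Any later point has some coordinate $j$ exceeding $2$. It is preceded by two points on its line in direction $j$, so it contributes at most $b_j$. Comparing with~\eqref{eq:diag} for $q=17$, we find that
\[17s-O(\lambda_0s+I)\leq16s+17^4\sum_jb_j\leq16s+O(\lambda_0s+I).\]
If $\lambda_0$ is small enough, then $s=O(I)$, and hence $d\leq e\leq s+66I=O(I)$.
\end{proof}

\begin{lem}\label{lem:linear}
There is an absolute constant $c_1\in(0,1)$ such that if $M$ is a power of $2$ and $\slope(Z^{[M]})\leq\lambda_0$, then $D(Z^{[M]})\geq c_1MD(Z)$.
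\end{lem}

\begin{proof}
Let $M=2^J$ and $\Sigma_j=\sum_{w\in\{+,-\}^j}D(Z^{w-})$. By~\eqref{eq:degrade} and Lemma~\ref{lem:gain}, $\Sigma_{j+1}\geq(2+c_0)\Sigma_j$ for $j<J$. Moreover, $\Sigma_J\leq\sum_{w\in\{+,-\}^J}D(Z^w)=2^JD(Z)$. Hence, $\Sigma_j\leq2^j\gamma^{J-j}D(Z)$, where $\gamma=2/(2+c_0)<1$.

The numbers $g_j=2^{-j}D(Z^{[2^j]})$ satisfy $g_0=D(Z)$ and
\[g_j-g_{j+1}=2^{-j-1}D\big((Z^{[2^j]})^-\big)\leq\gamma^{J-j}D(Z).\]
Thus, for a suitable absolute constant $j_0$, we have $g_j\geq D(Z)/2$ at $j=\max\{0,J-j_0\}$. Since $D(Z^{[M]})\geq2^jg_j$, the result follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:f2}]
Set $\eta=c_1\lambda_0/16$. We first claim that if $\slope(Z)=\lambda$ and $D(Z)=\lambda n$, then every source $X$ satisfies
\begin{equation}\label{eq:stable}
D(Z)-D(Z+X)\geq\lambda\big(2\eta n-D(X)\big).
\end{equation}

We may assume that $\lambda>0$. We begin by finding a positive integer $M\leq1/\lambda$ with $D(Z^{[M]})\geq2\eta n$. If $\lambda>\lambda_0/2$, take $M=1$. Otherwise, let $M$ be the power of $2$ with $\lambda_0/4<M\lambda\leq\lambda_0/2$ and let $W$ maximize $D(Z^{[M]}/W)-\lambda_0\codim W$. Then $\lambda_0\codim W\leq D(Z^{[M]})\leq M\lambda n$, so $\codim W\leq n/2$ and $D(Z_W)\geq\lambda n/2$. By maximality and~\eqref{eq:chain}, the source $(Z^{[M]})_W=(Z_W)^{[M]}$ has slope at most $\lambda_0$. Lemma~\ref{lem:linear} now gives $D(Z^{[M]})\geq c_1M\lambda n/2\geq2\eta n$.

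If $Z_1,\dots,Z_M$ are independent copies of $Z$, then the $X+Z_i$ are conditionally independent given $X$. Therefore,
\begin{align*}
M\big(D(Z)-D(Z+X)\big)&=M\,\II(X;X+Z)\geq\II(X;X+Z_1,\dots,X+Z_M)\\
&=D(Z^{[M]})-D(Z^{[M]}+X)\geq2\eta n-D(X).
\end{align*}
As the left-hand side is nonnegative and $M\leq1/\lambda$, this proves~\eqref{eq:stable}.

For a general $Z$, form its Harder--Narasimhan filtration $\FF_2^n=W_0\supsetneq W_1\supsetneq\dots\supsetneq W_l=0$. That is, writing $Z_i=Z_{W_{i-1}}/W_i$ and $n_i=\dim(W_{i-1}/W_i)$, choose each $W_i$ in turn to maximize $\lambda_i=D(Z_i)/n_i$. Then $\slope(Z_i)=\lambda_i$ and $\lambda_1\geq\dots\geq\lambda_l\geq0$. Let $X_i=X_{W_{i-1}}/W_i$. By~\eqref{eq:chain}, \eqref{eq:fibre} and~\eqref{eq:stable},
\[D(Z)-D(Z+X)\geq\sum_i\big(D(Z_i)-D(Z_i+X_i)\big)\geq\eta D(Z)+\sum_i\lambda_i\big(\eta n_i-D(X_i)\big).\]
The partial sums $\sum_{i\leq j}(\eta n_i-D(X_i))=\eta\codim W_j-D(X/W_j)$ are nonnegative. Summation by parts shows that the last sum above is nonnegative too.
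\end{proof}

To apply Theorem~\ref{thm:f2}, we need a supply of sources of small slope.

\begin{lem}\label{lem:boost}
For each $\epsilon\in(0,1]$, there is a positive integer $r(\epsilon)\leq(2/\epsilon)^C$ with the following property. If $Y$ is a source on $\FF_2^m$ with $m\geq1$ and $\HH(Y)\geq\epsilon m$, then there is a nonzero subspace $U$ such that the sum of $r(\epsilon)$ independent copies of $Y_U$ has slope at most $\eta$.
\end{lem}

\begin{proof}
Let $U$ be a minimal nonzero subspace with $\HH(Y_U)\geq\epsilon\dim U$. By minimality and the chain rule, $\slope(Y_U)\leq1-\epsilon$. We will show that, for any source $X$ and any $\theta\in[0,1]$,
\[\slope(X)\leq1-\theta\quad\Longrightarrow\quad\slope(X^-)\leq1-\theta-\theta(1-\theta)/24.\]
The lemma follows by applying this $O(\log(2/\epsilon))$ times.

The hypothesis passes to quotients, so it suffices to bound $\HH(X^-)$ from below. Say that $X$ lives on $\FF_2^q$ and $\HH(X)=hq$, where $h\geq\theta$. Let $X^\omega$ denote the law of $X$ given its side information $\omega$, and let
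\[\kappa=\HH(X^-)-\HH(X)=\EE_{\omega,\omega'}\,d[X^\omega;X^{\omega'}].\]
Fix $\omega'$ with $\EE_\omega d[X^\omega;X^{\omega'}]\leq\kappa$. By Theorem~\ref{thm:ggmt}(i), there is $W$ with $d[X^{\omega'};u_W]\leq11\kappa$, so that $\EE_\omega d[X^\omega;u_W]\leq12\kappa$. Since $D(X_W)\geq\max\{0,\dim W-hq\}$, equation~\eqref{eq:dist} gives
\[24\kappa\geq\HH(X/W)+D(X_W)\geq\theta(q-\dim W)+\theta(\dim W-hq)=\theta(1-h)q.\]
Hence, $\HH(X^-)/q\geq h+\theta(1-h)/24\geq\theta+\theta(1-\theta)/24$.
\end{proof}

\section{The inequality over the torus}\label{sec:torus}

If $H\subseteq\TT^n$ is a closed subgroup, not necessarily connected, then $\TT^n/H$ is a torus of dimension $m=\codim H$, and its $2$-torsion is a copy of $\FF_2^m$. We will apply Theorem~\ref{thm:f2} to such torsion subgroups for as long as we can, enlarging $H$ each time. This may be seen as dual to the reduction modulo $2$ by which Green, Manners and Tao~\cite{GMT23} bound the dimension of subsets of $\ZZ^n$ with small doubling. The following lemma describes where the process stops.

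\begin{lem}\label{lem:stop}
Let $Z$ and $S$ be independent random variables on $\TT^n$, where $Z$ has bounded density. Then there is a closed subgroup $H$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item $D((Z+S)_H)\leq(1-\eta)D(Z_H)$.
\item If $Y$ has bounded density and $S$ is a sum of independent terms, at least $r(\epsilon)$ of which are copies of $Y$, then
\[D(Y/H)-D((2\cdot Y)/H)\geq(1-\epsilon)\codim H.\]
\end{enumerate}
\end{lem}

\begin{proof}
The trivial subgroup satisfies (a). Suppose that $(H_i)$ is a chain of closed subgroups satisfying (a), and let $H$ be the closure of its union. If $f$ is the density of $Z$, then the density of $Z/H_i$, viewed on $\TT^n$, is the average of $f$ over cosets of $H_i$. By Parseval, these averages converge in $L^2$ along the chain to the average over cosets of $H$. They are uniformly bounded, so $D(Z/H_i)\to D(Z/H)$. The same holds for $Z+S$, so $H$ satisfies (a) by~\eqref{eq:chain}. By Zorn's lemma, we may therefore take $H$ to be maximal subject to (a).

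Let $m=\codim H$, which we may assume is positive, and let $V\cong\FF_2^m$ be the $2$-torsion of $\TT^n/H$. Doubling induces an isomorphism from $(\TT^n/H)/V$ to $\TT^n/H$, so
\[D(Y/H)-D((2\cdot Y)/H)=D((Y/H)_V)=m-\HH((Y/H)_V).\]
If (b) fails, then Lemma~\ref{lem:boost} gives a nonzero subspace $U\subseteq V$ such that the sum of $r(\epsilon)$ copies of $(Y/H)_U$ has slope at most $\eta$. Applying~\eqref{eq:fibre} in each quotient by a subspace of $U$, we see that $\slope((S/H)_U)\leq\eta$. By~\eqref{eq:fibre} and Theorem~\ref{thm:f2},
\[D\big(((Z+S)/H)_U\big)\leq D\big((Z/H)_U+(S/H)_U\big)\leq(1-\eta)D\big((Z/H)_U\big).\]
Let $H'\supsetneq H$ be the preimage of $U$ in $\TT^n$. We have $D(Z_{H'})=D(Z_H)+D((Z/H)_U)$, and similarly for $Z+S$. Thus, $H'$ satisfies (a), contradicting maximality.
\end{proof}

If $S$ is a sum of dilates of a single variable by successive powers of $2$, then the inequalities in (b) telescope. Each doubling of the number of summands then accounts for almost a full bit of deficiency in every dimension of $\TT^n/H$.

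\begin{thm}\label{thm:many}
If $A\subseteq\TT^n$ is compact and $R$-spread, then there is a positive integer $k\leq CR$ such that $\mu(kA)\geq2^{-Cn}$ and $\mu(kA+B)\geq\mu(B)^{1-\eta}$ for every compact $B\subseteq\TT^n$.
\end{thm}

\begin{proof}
Let $X$ be distributed according to a measure witnessing that $A$ is $R$-spread, and let $t=\log R\geq0$. Then $X$ has bounded density and $D(X/H)\leq t\codim H$ for every closed subgroup $H$. Write $r_l=r((l+1)^{-2})$ and, for $j\geq1$, set
\[S_j=\sum_{i=0}^j2^i\cdot(X_{i,1}+\dots+X_{i,r_{j-i}}),\]
where the $X_{i,l}$ are independent copies of $X$. Since $r_l$ is bounded by a polynomial in $l$, the variable $S_j$ takes values in $k_jA$, where $k_j=\sum_i2^ir_{j-i}\leq C2^j$.

Let $Z$ have bounded density. Apply Lemma~\ref{lem:stop} to $Z$ and $S_j$, obtaining a subgroup $H$ of codimension $m$. Summing (b) over $Y=2^i\cdot X$ for $0\leq i<j$ gives
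\[D(X/H)-D((2^j\cdot X)/H)\geq\Big(j-\sum_{l\geq1}(l+1)^{-2}\Big)m\geq(j-1)m.\]
Since $2^j\cdot X$ is an independent summand of $S_j$, it follows that $D((Z+S_j)/H)\leq(t+1-j)m$. Let $J=\lceil t\rceil+1$, so that $2^J\leq4R$. Combining the last bound with (a), we obtain
\begin{equation}\label{eq:step}
D(Z+S_j)\leq(1-\eta)D(Z)+(J-j)n\qquad\text{for }1\leq j\leq J.
\end{equation}

If $\mu(B)>0$, take $j=J$ and $Z$ uniform on $B$. By~\eqref{eq:support}, $\mu(k_JA+B)\geq\mu(B)^{1-\eta}$. Next, start from $Z=X$, for which $D(X)\leq Jn$, and apply~\eqref{eq:step} for $j=1,\dots,J$ in turn. This gives
\[D(X+S_1+\dots+S_J)\leq n\sum_{l\geq0}l(1-\eta)^l\leq Cn.\]
Hence, $k=1+k_1+\dots+k_J\leq CR$ has both of the required properties.
\end{proof}

We pass from $kA$ to $A$ in the way that Pl\"unnecke~\cite{P70} treated sums with an additive basis. His inequality (see~\cite[Section 6.5]{TV06}) states that if $P,Q$ are nonempty finite subsets of an abelian group with $|P+Q|\leq K|Q|$, then, for each $k\geq1$, some nonempty $Q'\subseteq Q$ has $|kP+Q'|\leq K^k|Q'|$.

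\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume that $\mu(B)>0$ and let $k$ be as in Theorem~\ref{thm:many}. For a positive integer $N$, let $E=[0,1/N]^n$, and let $P$ and $Q$ be the sets of points of $(N^{-1}\ZZ/\ZZ)^n$ within $\ell^\infty$-distance $1/N$ of $A$ and $B$, respectively. Then $A+E\subseteq P+E$, so $kA+E\subseteq kP+E$. By compactness, as $N\to\infty$, we have $|Q|/N^n\to\mu(B)$ and $K_N=|P+Q|/|Q|\to\mu(A+B)/\mu(B)$.

Take $Q'$ from Pl\"unnecke's inequality and set $B'=Q'+E$. Then
\[\mu(B')^{1-\eta}\leq\mu(kA+B')\leq\mu(kP+Q'+E)\leq K_N^k\,\mu(B').\]
Thus, $K_N^k\geq\mu(B')^{-\eta}\geq(|Q|/N^n)^{-\eta}$. Letting $N\to\infty$ gives $\mu(A+B)\geq\mu(B)^{1-\eta/k}$, as required.
\end{proof}

The same discretization, with $B=A$, shows that every compact $A$ with $\mu(A)>0$ satisfies
\begin{equation}\label{eq:pl}
\mu(A+A)\leq K\mu(A)\quad\Longrightarrow\quad\mu(kA)\leq K^k\mu(A).
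\end{equation}

\section{The covering theorems}\label{sec:cover}

We first observe that a spread set generates the torus quickly, and then that every set has a spread slice.

\begin{lem}\label{lem:cover}
If $A\subseteq\TT^n$ is compact and $R$-spread, then $kA=\TT^n$ for all
\[k\geq CR\log\big(2+\min\{n,\log(1/\mu(A))\}\big).\]
\end{lem}

\begin{proof}
Let $k_0\leq CR$ be given by Theorem~\ref{thm:many}. Starting from $B=k_0A$, which has measure at least $\max\{\mu(A),2^{-Cn}\}$, repeatedly add $k_0A$. Each step multiplies $\log(1/\mu(B))$ by at most $1-\eta$. Once $\mu(B)>\frac12$, we have $B+B=\TT^n$.
\end{proof}

\begin{lem}\label{lem:slice}
Let $A\subseteq\TT^n$ be compact with $\mu(A)>0$ and let $R_0\geq\dots\geq R_{n-1}>0$. Then there is a coset $x+H$ of a subtorus of some codimension $m$ on which $A$ has density at least $R_0\cdots R_{m-1}\mu(A)$ and such that, if $m<n$, the set $(A-x)\cap H$ is $2R_m$-spread in $H$.
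\end{lem}

\begin{proof}
Define the score of a coset of a subtorus of codimension $m$ to be the density of $A$ on it, divided by $R_0\cdots R_{m-1}$. The whole torus has score $\mu(A)$. Choose $x+H$ with score at least $\mu(A)$ and at least half the supremum of all scores. Let $\nu$ be the uniform measure on $(A-x)\cap H$ and let $\pi:H\to\TT^l$ be a quotient map with $l\geq1$. Each fibre of $\pi$ is a finite union of cosets of a subtorus of codimension $m+l$ in $\TT^n$. On each of these, the density of $A-x$ is at most $2R_m^l$ times its density on $H$. Hence, $\pi_*\nu\leq(2R_m)^l\mu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
We show by induction on $n$ that $kA=\TT^n$ for some $k\leq C'\rho^{-1}\log(2n)\sum_{i=1}^n1/i$, where $C'$ is a large absolute constant. The same then holds for all larger $k$.

Apply Lemma~\ref{lem:slice} with $R_i=3(n-i)/(\rho n)$. Since
\[R_0\cdots R_{n-1}\,\mu(A)\geq3^nn!/n^n>1,\]
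the resulting subtorus $H$ has codimension $m<n$. The slice is $2R_m$-spread, which forces $2R_m\geq1$. By Lemma~\ref{lem:cover}, $k_1A$ contains a coset of $H$ for some
\[k_1\leq C'\rho^{-1}\log(2n)\,\frac{n-m}n\leq C'\rho^{-1}\log(2n)\sum_{i=m+1}^n\frac1i.\]
If $m=0$, we are done. Otherwise, the image of $A$ in $\TT^n/H\cong\TT^m$ satisfies the hypothesis of the theorem. By induction, $k_2A$ meets every coset of $H$ for some $k_2\leq C'\rho^{-1}\log(2n)\sum_{i=1}^m1/i$, and so $(k_1+k_2)A=\TT^n$.
\end{proof}

\begin{rmk}
The simplex of Kannan and Lov\'asz~\cite{KL88} shows that one logarithm is needed. For $\rho\leq1/n$, let $A$ be the image in $\TT^n$ of $\{x\in\RR^n:x_i\geq0,\ \sum_ix_i/i\leq\rho\}$. Each $m$-dimensional coordinate face has measure at least $\rho^m$. Every quotient map to $\TT^m$ is surjective on some $m$-dimensional coordinate subtorus, so $\mu(\pi(A))\geq\rho^m$. However, $kA$ misses $(\frac12,\dots,\frac12)$ whenever $k\rho<\frac12\sum_{i\leq n}1/i$.
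\end{rmk}

\begin{proof}[Proof of Theorem~\ref{thm:bog}]
For (i), apply Lemma~\ref{lem:slice} with every $R_i=R$. The slice has density at least $R^m\alpha$, so $m\leq\log(1/\alpha)/\log R$. If $m=n$, there is nothing more to prove. Otherwise, Lemma~\ref{lem:cover} shows that $kA$ contains a coset of $H$.

For (ii), let $X$ be uniform on $A$ and let $S$ be the sum of $r=r(\epsilon/3)$ further independent copies of $X$. Apply Lemma~\ref{lem:stop} with $Z=X$ to obtain $H$. Let $X_1,X_2$ be copies of $X$ which lie in the same coset of $H$ and are conditionally independent given that coset. Then $(X_1+X_2)/H=(2\cdot X_1)/H$, and conditioning on $X_2$ shows that $D((X_1+X_2)_H)\leq D(X_H)$. Since $X_1+X_2\in A+A$,
\[D(X)-\log K\leq D(X_1+X_2)\leq D((2\cdot X)/H)+D(X_H).\]
Thus, $D(X/H)-D((2\cdot X)/H)\leq\log K$, and (b) gives
\[\codim H\leq(1-\epsilon/3)^{-1}\log K\leq(1+\epsilon/2)\log K.\]

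On the other hand, by (a), the inequality $D((X+S)/H)\leq D(X/H)$ and~\eqref{eq:pl},
\[\eta D(X_H)\leq D(X_H)-D((X+S)_H)\leq D(X)-D(X+S)\leq(r+1)\log K.\]
Hence, $A$ has density at least $K^{-(r+1)/\eta}$ on some coset of $H$, and so on some coset of the identity component of $H$. Apply (i) inside this coset with $\log R=2(r+1)/(\eta\epsilon)$. This needs $C_\epsilon\log\log(4K)$ summands and adds at most $(\epsilon/2)\log K$ to the codimension.
\end{proof}

\section{The transfer to groups of prime order}\label{sec:prime}

It remains to prove Theorem~\ref{thm:prime}. We use a standard limiting argument of the kind studied by Szegedy~\cite{Sz18}.

\begin{proof}[Proof of Theorem~\ref{thm:prime}]
Suppose that one of the statements fails for a sequence $\delta_j\to0$, with primes $p_j\to\infty$ and sets $A_j,B_j$, where $B_j=A_j$ in (ii) and (iii). All limits below are taken along a fixed nonprincipal ultrafilter.

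For $\xi=(\xi_j)$ in the ultraproduct of the groups $\ZZ/p_j\ZZ$, consider the limits of the normalized Fourier coefficients $\widehat{1_{A_j}}(\xi_j)$ and $\widehat{1_{B_j}}(\xi_j)$. By Parseval, these vanish outside a countable subgroup $\Gamma$. As $\Gamma$ is torsion-free, its dual $G$ is an inverse limit of tori. If $\xi^1,\dots,\xi^m\in\Gamma$ are linearly independent, then, by Weyl's criterion, the points $(\xi^l_jx/p_j)_{l\leq m}$ equidistribute in $\TT^m$. The measures with densities $1_{A_j}$ and $1_{B_j}$ therefore converge, on each such torus, to the projections of measures $f\mu$ and $g\mu$ on $G$, where $f,g:G\to[0,1]$ have the limiting Fourier coefficients.

For any $\gamma>0$, at most $\gamma^{-2}$ Fourier coefficients of $1_{A_j}$ exceed $\gamma$ in absolute value. The others contribute at most $\gamma$ to $1_{A_j}*1_{B_j}$ in $L^2$, and at most $\gamma$ to the $k$-fold convolution $1_{A_j}^{*k}$ in $L^\infty$ when $k\geq3$. The first fact shows that $1_{A_j}*1_{B_j}$ converges in distribution to $f*g$, so
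\begin{equation}\label{eq:lim1}
\lim|A_j+B_j|/p_j\geq\mu(\{f*g>0\}).
\end{equation}
The second shows that, for $k\geq3$ and any sequence $x_j\in\ZZ/p_j\ZZ$,
\begin{equation}\label{eq:lim2}
\lim1_{A_j}^{*k}(x_j)=f^{*k}(x),\qquad\text{where $x\in G$ is given by }x(\xi)=\lim\xi_jx_j/p_j.
\end{equation}

Next, we pass to a torus. Choose symmetric neighbourhoods of $0$ in $G$, shrinking quickly enough that almost every point of $\{f>0\}$ is a density point of this set with respect to them, and likewise for $\{g>0\}$. Take compact sets $A'\subseteq\{f>0\}$ and $B'\subseteq\{g>0\}$ of such density points, each omitting measure at most $\gamma$, with $B'=A'$ if $g=f$. If $a\in A'$ and $b\in B'$, then $\{f>0\}-a$ and $b-\{g>0\}$ each fill more than half of a small neighbourhood of $0$, so $f*g(a+b)>0$. Since $f*g$ is continuous and $A'+B'$ is compact, there is a continuous surjective homomorphism $\pi:G\to\TT^n$ such that $\tilde A=\pi(A')$ and $\tilde B=\pi(B')$ satisfy
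\begin{equation}\label{eq:lift}
\pi^{-1}(\tilde A+\tilde B)\subseteq\{f*g>0\}.
\end{equation}
Note that $\mu(\tilde A)\geq\int f-\gamma$ and $\mu(\tilde B)\geq\int g-\gamma$.

For (i), let $\xi^1,\dots,\xi^m\in\Gamma$ be linearly independent. Averaging $1_{A_j}$ over translates of the corresponding Bohr set of radius $\delta_j\to0$ does not change its limit on $\TT^m$. By spreadness, this limit has density at most $R^m\int f$. If $\gamma\leq\alpha/2$, the normalized image of $f1_{A'}\mu$ therefore shows that $\tilde A$ is $2R$-spread. Combining Theorem~\ref{thm:main} with~\eqref{eq:lim1} and~\eqref{eq:lift} and letting $\gamma\to0$, we obtain $\lim|A_j+B_j|/p_j\geq(\int g)^{1-c/2R}$. After halving $c$, this contradicts the choice of $A_j$ and $B_j$.

For (ii) and (iii), we have $\mu(\tilde A)\geq\alpha-\gamma$. In (iii), we also have $\mu(\tilde A+\tilde A)\leq K\int f\leq K(\mu(\tilde A)+\gamma)$. Since codimensions are integers, taking $\gamma$ small in Theorem~\ref{thm:bog} shows that $2k\tilde A$ contains a coset of a subtorus whose codimension $m$ obeys the required bound, for some $k\geq2$ of the required order. By~\eqref{eq:lift}, $f^{*2k}$ is positive on the preimage of this coset, which has the form
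\[\{x\in G:x(\xi^l)=y_l\text{ for }1\leq l\leq m\}\]
with $\xi^1,\dots,\xi^m$ linearly independent. By equidistribution, there are $z_j$ with $\lim\xi_j^lz_j/p_j=y_l$ for each $l$. By assumption, the Bohr set with centre $z_j$, frequencies $\xi_j^l$ and radius $\delta_j$ contains a point $x_j\notin2kA_j$. But then~\eqref{eq:lim2} gives a zero of $f^{*2k}$ in the set above, a contradiction.
\end{proof}

\medskip

We end with two problems. The first is to decide whether the factor $\log^2(2n)$ in Theorem~\ref{thm:flat} can be replaced by $\log(2n)$, or whether general sets behave differently from simplices. The second is to prove Theorem~\ref{thm:bog}(ii), even with codimension $O(\log K)$, for a bounded number of summands. Over $\FF_2^n$, the examples in~\cite{HKL26} show that boundedly many independent summands need not be nearly invariant under any subspace of the conjectured codimension. We therefore expect this to require an idea beyond the contraction argument used here.

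\end{document}
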